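# Computing Lewis weights to high precision at a cost per digit independent of $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two randomized algorithms for computing $\epsilon$-estimates of the $\ell_p$-Lewis weights of $A\in\mathbb R^{m\times n}$ for $p>2$. The first uses $\widetilde O(\sqrt p+p^{2/5}\log^{4/5}(1/\epsilon))+O(\log(1/\epsilon))$ leverage score computations, where $\widetilde O$ hides only powers of $\log(mp)$. With other parameters it uses $\widetilde O(p^3)+O(\log(1/\epsilon)/\log\log(1/\epsilon))$. Up to powers of $\log(mp)$, this improves the bound $O(p^2\log(m/\epsilon))$ of Gribling, Sidford, and Zhang and the later bound $O(p\log(mp/\epsilon))$ of Padmanabhan. The second algorithm depends only logarithmically on $p$. With the latest bounds for matrix multiplication it takes $m^{9/4+o(1)}\log(p/\epsilon)$ operations. For $m=O(n)$ this is the best known exponent for a single leverage score computation.

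## 1 Introduction

Let $A\in\mathbb R^{m\times n}$ have full column rank and nonzero rows $a_i^\top$. Its *leverage scores* are $\sigma(A)_i=a_i^\top(A^\top A)^{-1}a_i$. Lewis weights play the same role for $\ell_p$ that leverage scores play for $\ell_2$. They are used in row sampling and in barriers for linear programming. Their limit $p\to\infty$ is the $D$-optimal design problem, which is dual to the John ellipsoid problem.

**Definition.** The *$\ell_p$-Lewis weights* $\sigma_p(A)$ are the unique $w\in\mathbb R^m_{>0}$ with $w=\sigma(W^{1/2-1/p}A)$, where $W=\mathrm{Diag}(w)$. An *$\epsilon$-estimate* is a vector $\widehat w$ with $(1-\epsilon)\sigma_p(A)\le\widehat w\le(1+\epsilon)\sigma_p(A)$.

A *leverage score computation* returns $\sigma(DA)$ for a chosen positive diagonal matrix $D$. The nearly dimension-free algorithms in the literature spend $\mathrm{poly}(p)$ such computations on each digit of the answer. We ask:

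> *Must each additional digit of $\sigma_p(A)$ become more expensive as $p$ grows?*

The answer is no, both for the number of leverage score computations and for the running time.

### 1.1 Prior work

Cohen and Peng [CP15] gave a contractive iteration for $p<4$. For $p\ge4$, Lee and Sidford [LS19] used $\sqrt n\,p^2\,\mathrm{polylog}(m/\epsilon)$ leverage score computations, and Fazel, Lee, Padmanabhan, and Sidford [FLPS22] used $O(p^3\log(mp/\epsilon))$. Gribling, Sidford, and Zhang [GSZ26] lowered the power of $p$ to two through local relative smoothness.

Padmanabhan [Pad26, Corollary 1.4] then proved that, for every $p>2$, the fixed-point iteration gives an $\epsilon$-estimate with $O(p\log(mp/\epsilon))$ leverage score computations. That paper reports an independent proof by Chen. We use this result below.

Newton's method converges faster, and Li et al. [LYJGH26] implement it with leverage scores for nondegenerate John ellipsoid problems. However, the number of queries needed to form a Hessian column by column depends on the dimension. For $p=\infty$, interior point methods [NN94, Ans02] take about $\sqrt m$ Newton steps per digit. This amounts to $m^{\omega+1/2}$ operations per digit, where $\omega$ is the exponent of matrix multiplication.

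### 1.2 Our results

Throughout, $0<\epsilon\le1/10$, $L=\log(1/\epsilon)$, and $\Lambda=\log(mp)$.

**Theorem 1.** *For $p>2$, there are algorithms that access $A$ only through leverage score computations and output an $\epsilon$-estimate of $\sigma_p(A)$ with high probability. The numbers of computations they use are*

1. $O(\sqrt p\,\Lambda^3+p^{2/5}\Lambda^{3/5}L^{4/5}+L)$, *which is in particular* $O(p^2\Lambda^3+L)$;
2. $O(p^3\Lambda^5+L/\log L)$.

| Leverage score computations | Reference |
|---|---|
| $O(p^3\Lambda+p^3L)$ | [FLPS22] |
| $O(p^2\Lambda+p^2L)$ | [GSZ26] |
| $O(p\Lambda+pL)$ | [Pad26] |
| $\widetilde O(\sqrt p+p^{2/5}L^{4/5})+O(L)$ | Theorem 1(1) |
| $\widetilde O(p^3)+O(L/\log L)$ | Theorem 1(2) |

*Table 1: Bounds for $\epsilon$-estimates when $p\ge4$.*

Theorem 1 counts queries only. Between queries, its algorithms solve convex programs in up to $m^2$ variables that do not involve $A$.

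Our second theorem counts all operations. Let $\omega(a)$ be the exponent for multiplying an $m\times m$ matrix by an $m\times m^a$ matrix, and set
$$\omega_*=\max\{\omega,\ \omega(1/2)+1/4\}.$$
The laser method gives $\omega(1/2)<2.043$ and $\omega_*<2.372$ [ADVXXZ25]. Recent preprints give $\omega\le9/4$ [Ope26] and $\omega(1/2)=2$ [Uzn26], and hence $\omega_*=9/4$. In both cases the bound on $\omega_*$ equals the bound on $\omega$.

**Theorem 2.** *For $p>2$, an $\epsilon$-estimate of $\sigma_p(A)$ can be computed in $m^{\omega_*+o(1)}\log(p/\epsilon)$ expected operations.*

For comparison, the algorithm of [Pad26] takes $O(p\,mn^{\omega-1}\log(mp/\epsilon))$ operations. Theorem 2 improves the dependence on $p$ exponentially, and it is faster when $p$ is large compared with $m/n$. Its proof also covers $p=\infty$.

**Corollary 3.** *Let $\{x:x^\top H_*^{-1}x\le1\}$ be the minimum-volume ellipsoid containing all $\pm a_i$. Weights $u>0$ with $e^{-\epsilon}H_*\preceq A^\top\mathrm{Diag}(u)A\preceq e^\epsilon H_*$ can be computed in $m^{\omega_*+o(1)}\log(1/\epsilon)$ expected operations.*

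### 1.3 Approach

Both algorithms minimize the vector potential of [FLPS22, GSZ26].

For Theorem 1, we use that its Hessian is entrywise nonnegative. We show that such a matrix can be learned spectrally from a number of matrix-vector products that is polylogarithmic in its dimension. Each product costs one leverage score computation, and the learned matrix then preconditions all later steps. Recovering preconditioners by regret minimization is an idea of [JLMSST23]; in [JLT25] it is applied to the Laplacian Hessians that arise for Forster transforms. Our warm start combines a contracting proximal method [DN20] with gradient truncation from packing linear programs [AO15].

For Theorem 2, we reduce to $O(\log(mp/\epsilon))$ regularized subproblems with a growing parameter $\kappa$. Within one subproblem, the matrix $A^\top\mathrm{Diag}(u)A$ changes substantially in only about $m/\kappa$ directions. Relative smoothness [LFN18, GSZ26] lets us replace $-\log\det$ by a surrogate that is exactly quadratic in the other directions, so its gradients are cheap.

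For $\kappa\le\sqrt m$ we minimize the surrogate by accelerated gradient descent. For $\kappa>\sqrt m$ we follow a path in about $m^{1/4}$ long steps and update an approximate inverse Hessian lazily. The lazy updates are modeled on [CLS19, JKLPS20]. The estimate that permits them is a form of strong self-concordance [LLV20].

### 1.4 Preliminaries: paper organization and notation

Section 2 proves Theorem 1. Sections 3 and 4 prove Theorem 2 and Corollary 3, using two general lemmas from Appendix A.

**General notation.** We work in exact real arithmetic, with unit-cost powers, logarithms, and Gaussian samples. Operations on vectors are entrywise, and $U=\mathrm{Diag}(u)$, $V=\mathrm{Diag}(v)$. We write $X\approx_\delta Y$ for $e^{-\delta}Y\preceq X\preceq e^\delta Y$, and use the same notation entrywise for vectors. For a convex function $G$, set
$$D_G(x,y)=G(x)-G(y)-\langle\nabla G(y),x-y\rangle,\qquad S_G(x,y)=D_G(x,y)+D_G(y,x).$$
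An error is *negligible* if, for any prescribed constant $c$, it can be made at most $m^{-c}$ by adjusting constants. In Section 2 the threshold is $(mp)^{-c}$.

**Lewis weight notation.** Let $\alpha=2/(p-2)$, with $\alpha=0$ for $p=\infty$. Define
$$H(u)=A^\top UA,\qquad Q(u)=AH(u)^{-1}A^\top,\qquad \tau_i(u)=Q(u)_{ii},$$
$$f(u)=-\log\det H(u),\qquad \psi(u)=\tfrac1{1+\alpha}\textstyle\sum_iu_i^{1+\alpha},\qquad F=f+\psi .$$
The numbers $u_i\tau_i(u)\le1$ are the leverage scores of $U^{1/2}A$, so one computation gives $\tau(u)$.

Let $v_*$ minimize $F$ over $u\ge0$, and put $F_*=F(v_*)$. The optimality conditions give $v_*\le1$. They also give $\sigma_p(A)=v_*^{1+\alpha}=\tau(v_*)^{p/2}$ for $p<\infty$, and $H(v_*)=H_*$ for $p=\infty$.

With $\circ$ denoting the entrywise product,
$$\nabla f=-\tau,\qquad\nabla^2f=Q\circ Q,\qquad x^\top\nabla^2f(u)x=\|H(u)^{-1/2}H(x)H(u)^{-1/2}\|_F^2. \tag{1}$$
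By the AM–GM inequality, a symmetric entrywise nonnegative matrix $N$ satisfies, for every $u>0$,
$$N\preceq\mathrm{Diag}(Nu/u).\qquad\text{In particular,}\quad\nabla^2f(u)\preceq\mathrm{Diag}(\tau(u)/u). \tag{2}$$
By the Schur product theorem,
$$H(u)\approx_\delta H(u')\quad\text{implies}\quad\tau(u)\approx_\delta\tau(u')\ \text{ and }\ \nabla^2f(u)\approx_{2\delta}\nabla^2f(u'). \tag{3}$$
Finally, if $\lambda_j$ are the eigenvalues of $H(u')^{-1}H(u)$, then
$$D_f(u,u')=\textstyle\sum_j(\lambda_j-1-\log\lambda_j). \tag{4}$$

**Lemma 4.** *If $\delta\le1$ and $F(u)-F_*\le\delta^2/3$, then $H(u)\approx_\delta H(v_*)$. If $H(u)\approx_{\epsilon/p}H(v_*)$, then $\tau(u)^{p/2}$ is an $\epsilon$-estimate.*

*Proof.* We have $F(u)-F_*\ge D_f(u,v_*)$, and $e^t-1-t>\delta^2/3$ whenever $|t|>\delta$. So (4) gives the first claim. The second follows from (3). ∎

## 2 Algorithm based on learning the Hessian

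Here we prove Theorem 1. We first reach a neighborhood of $v_*$ on which $\nabla^2F$ is nearly constant, and then learn that matrix.

### 2.1 A warm start

**Proposition 5.** *For $p>2$, a $\frac1{40}$-estimate can be found with $O(\sqrt p\,\Lambda^3)$ leverage score computations.*

*Proof.* Let $\zeta=(100mp)^{-3}$. If $\alpha\log(1/\zeta)>1/2$, then $p=O(\Lambda)$ and [Pad26] suffices. Otherwise put $\theta=\sqrt\alpha\le1/2$ and
$$\mathrm{KL}(x,z)=\textstyle\sum_i\bigl(x_i\log(x_i/z_i)-x_i+z_i\bigr).$$
On the box $\mathcal Z=[\zeta,1]^m$ we have $D_\psi\ge\frac\alpha2\mathrm{KL}$. The point $z_*=\max(v_*,\zeta)\in\mathcal Z$ satisfies $F(z_*)\le F_*+m\zeta$.

*Outer iteration.* Start with $y=z=\mathbf 1$. Given $y$ and $z$, put $y(x)=(1-\theta)y+\theta x$, and let $\bar x>0$ minimize
$$G(x)=\theta^{-2}f(y(x))+\theta^{-1}\psi(x)+\mathrm{KL}(x,z).$$
Set $y^+=y(\bar x)$, and let $z^+$ be $\bar x$ clipped to $\mathcal Z$. Clipping moves each coordinate toward that of $z_*$. Therefore
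$$G(z_*)-G(\bar x)=D_G(z_*,\bar x)\ge(1+\theta/2)\,\mathrm{KL}(z_*,z^+).$$
Multiply by $\theta^2$ and use the convexity of $f$ and $\psi$ to get
$$F(y^+)+\theta^2(1+\theta/2)\mathrm{KL}(z_*,z^+)\le(1-\theta)F(y)+\theta F(z_*)+\theta^2\mathrm{KL}(z_*,z).$$
Hence the potential $\mathcal E=F(y)-F_*+\theta^2(1+\theta/2)\mathrm{KL}(z_*,z)$ satisfies $\mathcal E^+\le(1-\theta/3)\mathcal E+\theta m\zeta$. Initially $\mathcal E=O(m)$. After $O(\Lambda/\theta)$ iterations, $\mathcal E\le4m\zeta$, and Lemma 4 gives the estimate.

*An invariant.* The gradient of $G$ is
$$r(x)=\theta^{-1}\bigl(x^\alpha-\tau(y(x))\bigr)+\log(x/z).$$
If $x_i>1/\theta$, then $\tau_i(y(x))<1$ and so $r_i(x)>0$. Thus $\bar x\le1/\theta$, and $r(\bar x)=0$ gives $\tau(y^+)\le1+O(\theta\Lambda)$. The same bound holds at the initial $y$.

*Inner iteration.* It remains to minimize $G$ with $O(\Lambda^2)$ gradients. Fix a negligible $\zeta'\le\zeta$ with $\log(1/\zeta')=O(\Lambda)$, and consider $x\in[\zeta',2/\theta]^m$. Each $\tau_i$ is convex, so
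$$\tau(y)/(1-\theta)=\tau(y(0))\ge\tau(y(x))+\theta\,\nabla^2f(y(x))\,x .$$
Also $\nabla^2G(x)x=\nabla^2f(y(x))x+\theta x^\alpha+\mathbf 1$. Together with the invariant, these give $\nabla^2G(x)x\le r+\ell\mathbf 1$ for some $7\le\ell=O(\Lambda)$, where $r=r(x)$. The matrix $\nabla^2G$ is entrywise nonnegative. By (2),
$$r\ge-\ell,\qquad\nabla^2G(x)\preceq\mathrm{Diag}\bigl((r+\ell)/x\bigr).$$

Set $q=\min(r/\ell,1)\in[-1,1]^m$, $x^+=xe^{-q/4}$, and $\Xi=\sum_ix_ir_iq_i\ge0$. Entrywise,
$$(r+\ell)q^2\le2rq,\qquad q^2\le rq/\ell,\qquad 0\le r/\ell-q\le rq/\ell .$$
We have $x_i^+-x_i=-\beta_ix_iq_i/4$ with $\beta_i\in[0.88,1.14]$. Along the step the Hessian grows by a factor of at most $2$, by (3). Thus
$$G(x^+)\le G(x)-0.22\,\Xi+\tfrac{2\cdot1.14^2}{16}\,\Xi\le G(x)-\Xi/20 .$$
Moreover,
$$\mathrm{KL}(\bar x,x^+)-\mathrm{KL}(\bar x,x)\le\tfrac14\langle q,\bar x-x\rangle+\tfrac1{16}\textstyle\sum_ix_iq_i^2\le-\frac1{4\ell}\langle r,x-\bar x\rangle+\frac5{16\ell}\Xi .$$
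Since $\langle r,x-\bar x\rangle\ge G(x)-G(\bar x)+\mathrm{KL}(\bar x,x)$, the quantity
$$\mathrm{KL}(\bar x,x)+\tfrac7\ell\bigl(G(x)-G(\bar x)\bigr)$$
contracts by the factor $1-\frac1{4\ell}$.

The bound $x\le2/\theta$ is preserved, because coordinates above $1/\theta$ decrease. After each step we raise all coordinates to at least $\zeta'$, which adds $O(m\zeta'/\theta)$ to the displayed quantity. At the starting point $x=z$ it is at most $\mathrm{poly}(mp)$, so it is negligible after $O(\Lambda^2)$ steps.

Replacing $\bar x$ by the final $x$ then changes $G(\bar x)$ and $z^+$ negligibly. By (3) and (4), the same holds for $\tau(y^+)$. The outer analysis and the invariant are therefore unaffected. ∎

### 2.2 Learning a nonnegative matrix from products

Let $\mathcal K$ be the set of symmetric, entrywise nonnegative $m\times m$ matrices $K$ with $0\preceq K\preceq I$.

**Lemma 6.** *Let $K\in\mathcal K$ be unknown, let $\lambda>0$, and let $0<\gamma\le1/10$. With high probability one can find $\widetilde K\in\mathcal K$ with $\widetilde K+\lambda I\approx_\gamma K+\lambda I$ from*
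$$O\bigl((1+\lambda^{-2})\,\gamma^{-5}\log^3(2m+1/\lambda)\bigr)$$
*products $Kx$. It suffices that each product be available to any prescribed positive accuracy.*

*Proof.* Suppose first that we know a matrix $B$ with $K+\lambda I\preceq B\preceq3(K+\lambda I)$. We will choose $K_0,\dots,K_{T-1}\in\mathcal K$ with $K_t\preceq B$. Put
$$E_t=B^{-1/2}(K-K_t)B^{-1/2},\qquad S_t=\textstyle\sum_{j<t}E_j .$$
A product with $S_t$ costs one product with $K$. Let $q=\lceil\log_2m\rceil+2$, and let $\nu_t=\|S_t\|_{2q}$ be the Schatten norm. Since $\|E_t\|\le1$, we have $\|E_t\|_{2q}\le\sqrt2$.

In round $t$, put $X=B^{-1/2}S_t^q$ and $Y=B^{-1/2}S_t^{q-1}$, with rows $x_i$ and $y_i$. Draw a fresh $m\times s$ matrix $\Gamma$ with independent $N(0,1/s)$ entries. Compute $Y\Gamma$ and $KY\Gamma$ using $qs$ products. Then choose any $K_t\in\mathcal K$ with
$$K_t\preceq B,\qquad K_tY\Gamma=KY\Gamma. \tag{5}$$
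This convex problem is feasible because $K$ solves it.

Let $\xi=\gamma\min(\lambda,1)/72$ and $s=O(\xi^{-2}\log(mT(2+1/\lambda)))$. By the Johnson–Lindenstrauss lemma, with high probability the matrix $R=X(I-\Gamma\Gamma^\top)Y^\top$ satisfies $|R_{ij}|\le\xi\|x_i\|\|y_j\|$ for all $i,j$. This event does not depend on $K_t$. By (5) and nonnegativity,
$$\langle E_t,S_t^{2q-1}\rangle=\langle K-K_t,R\rangle\le\xi\sum_{i,j}(K+K_t)_{ij}\|x_i\|\|y_j\|\le2\xi\|X\|_F\|Y\|_F\le\frac{2\sqrt2\,\xi}\lambda\,\nu_t^{2q-1}.$$
The last step uses $B\succeq\lambda I$ and Hölder's inequality.

For $k\ge2$, the function $\frac12\|\cdot\|_k^2$ is $(k-1)$-smooth in the Schatten $k$-norm [BCL94]. Hence
$$\nu_{t+1}^2\le\nu_t^2+6\xi\nu_t/\lambda+4q. \tag{6}$$
Summing shows that $\nu=\max_{t\le T}\nu_t$ satisfies $\nu^2\le6T\xi\nu/\lambda+4qT$. For $T=\lceil576q/\gamma^2\rceil$ this gives
$$\nu/T\le6\xi/\lambda+2\sqrt{q/T}\le\gamma/6 .$$
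So $\widetilde K=\frac1T\sum_tK_t$ satisfies $\pm(K-\widetilde K)\preceq\frac\gamma2(K+\lambda I)$, as required. The number of products is $Tqs$.

To obtain $B$, take $B=(1+\lambda)I$ if $\lambda\ge1$. Otherwise, recursively compute $\widetilde K$ for the parameters $(2\lambda,1/10)$ and take $B=e^{1/10}(\widetilde K+2\lambda I)$. The costs of these calls decrease geometrically.

With inexact products, impose the equation in (5) only up to a tolerance. This adds an arbitrarily small term to the bound on $\langle E_t,S_t^{2q-1}\rangle$. If $\nu_t\ge1$, the slack $2\sqrt2<3$ absorbs it. If $\nu_t<1$, then (6) follows from the triangle inequality. ∎

### 2.3 Preconditioned descent

*Proof of Theorem 1.* Fix $\gamma\le1/10$ and $r\in[1,p]$. Compute a $\gamma/4$-estimate $w$, and put $v=w^{1/(1+\alpha)}$. The box $\mathcal B=\{u:u\approx_{\gamma/(2+2\alpha)}v\}$ contains $v_*$. Let
$$C=\mathrm{Diag}(\tau(v)/v),\qquad K=C^{-1/2}\nabla^2f(v)C^{-1/2}.$$
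By (1) and (2), $K\in\mathcal K$. By (3), the quotient $(\tau(v)-\tau(v+tx))/t$ approximates $\nabla^2f(v)x$ to any prescribed accuracy for a computable $t>0$. So a product with $K$ costs one leverage score computation.

We have $\nabla^2F(u)=\nabla^2f(u)+\alpha U^{\alpha-1}$ and $v_*^\alpha=\tau(v_*)$. By (3),
$$\nabla^2F(u)\approx_\gamma C^{1/2}(K+\alpha I)C^{1/2}\qquad(u\in\mathcal B).$$
Apply Lemma 6 with $\lambda=r\alpha$, at a cost of $O((p/r)^2\gamma^{-5}\Lambda^3)$ computations. Then $P=C^{1/2}(\widetilde K+\lambda I)C^{1/2}$ satisfies
$$e^{-2\gamma}r^{-1}P\preceq\nabla^2F(u)\preceq e^{2\gamma}P\qquad(u\in\mathcal B). \tag{7}$$

By (1), (2), and Lemma 4, it suffices to reach $\|u-v_*\|_C\le\epsilon/(10p)$. Initially $\|v-v_*\|_C^2\le n$. Also $\lambda C\preceq P\preceq(1+\lambda)C$, and $(1+\lambda)/\lambda\le p/2$. It is therefore enough to shrink $\|u-v_*\|_P$ by a factor $e^{O(L+\Lambda)}$.

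For part 1, take $\gamma=1/10$ and obtain $w$ from Proposition 5. For a $\beta$-smooth convex function, accelerated projected gradient descent [Tse08] queries only feasible points and has error $O(\beta\|u_0-v_*\|^2/k^2)$ after $k$ steps. Run it on $\mathcal B$ in the $P$-norm, with restarts. By (7), the distance to $v_*$ halves every $O(\sqrt r)$ steps. The total count is
$$O\bigl(\sqrt p\,\Lambda^3+(p/r)^2\Lambda^3+\sqrt r\,L\bigr).$$
Taking $r$ to be the point of $[1,p]$ nearest to $(p^2\Lambda^3/L)^{2/5}$ gives part 1.

For part 2, take $r=1$ and $\gamma=\min(1/10,L^{-1/20})$, and obtain $w$ from [Pad26]. Repeatedly replace $u$ by the $P$-norm projection of $u-P^{-1}\nabla F(u)$ onto $\mathcal B$. By (7), each step multiplies $\|u-v_*\|_P$ by at most $e^{2\gamma}-1\le3\gamma$. The total count is $O(p^2\Lambda^3L^{1/4}+L/\log L)$. By Young's inequality, its first term is at most $p^3\Lambda^{9/2}+L^{3/4}$. ∎

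## 3 Reduction to regularized subproblems

We now turn to Theorem 2. For $2<p<4$ it follows from [Pad26], so assume $0\le\alpha\le1$. We may also assume that $m$ exceeds a large constant, by taking the direct sum of $A$ with an identity matrix.

For $\kappa\ge2$ and $z\in(0,3]^m$, let
$$\mathcal P_z(v)=\kappa\bigl(F(v)-F(z)\bigr)+\tfrac12\textstyle\sum_iz_i/v_i .$$
Call $v$ *$\kappa$-good* if $1/\kappa\le v\le3$, $\tau(v)\le6$, and $\mathcal P_z(v)\le24m$ for every such $z$. A $\kappa$-good point satisfies $F(v)-F_*\le24m/\kappa$. The point $\mathbf 1$ is $2$-good, since $F(\mathbf 1)-F(z)\le\langle\mathbf 1-\tau(\mathbf 1),\mathbf 1-z\rangle\le m$.

Given a $\kappa$-good point $v$, define the slack $s(u)=u-v/2$, the domain $\Omega=\{u:s(u)>0\}$, and
$$\Phi(u)=\kappa F(u)+\tfrac12\|u-v\|_{V^{-1}}^2-\textstyle\sum_i\log s_i(u).$$
Let $\bar u$ minimize $\Phi$, and write $\|x\|_u^2=x^\top\nabla^2\Phi(u)x$. We have $\|x/s(u)\|_2\le\|x\|_u$. By (3),
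$$s(u)\approx_\delta s(u')\quad\text{implies}\quad u\approx_\delta u'\ \text{ and }\ \nabla^2\Phi(u)\approx_{2\delta}\nabla^2\Phi(u'). \tag{8}$$

**Lemma 7.** *We have $\Phi(v)-\Phi(\bar u)\le26m$ and $\sum_i\bar u_i/v_i\le104m$. If $\|u-\bar u\|_{\bar u}\le1/m$, then $\max(u,1/\kappa)$ is $\frac32\kappa$-good.*

*Proof.* Write $s=s(\bar u)$. Stationarity gives
$$\tau_i(\bar u)=\bar u_i^\alpha+\kappa^{-1}\bigl(\bar u_i/v_i-1-1/s_i\bigr).$$
If $\bar u_i>5/2$, the right side is at least $1-7/(6\kappa)\ge5/12>1/\bar u_i$, which is impossible. So $\bar u\le5/2$, and consequently $\tau(\bar u)\le5$.

We may therefore take $z=\bar u$ in the definition of goodness. Using $\log(2t)\le t/4+2$,
$$0\le\Phi(v)-\Phi(\bar u)\le\kappa\bigl(F(v)-F(\bar u)\bigr)+\textstyle\sum_i\log(2\bar u_i/v_i)\le26m-\frac14\sum_i\bar u_i/v_i .$$
This proves the first assertion.

Now fix $z\in(0,3]^m$ and put $y=(v+z)/2$. The three terms of $0=\langle\nabla\Phi(\bar u),\bar u-y\rangle$ satisfy
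$$\begin{aligned}
\kappa\langle\nabla F(\bar u),\bar u-y\rangle&\ge\kappa\bigl(F(\bar u)-F(z)\bigr)-\tfrac\kappa2\bigl(F(v)-F(z)\bigr),\\
\langle\bar u-v,\bar u-y\rangle_{V^{-1}}&\ge-\tfrac1{16}\|z-v\|^2_{V^{-1}}\ge-\tfrac3{16}\textstyle\sum_iz_i/v_i-m,\\
-\textstyle\sum_i(\bar u_i-y_i)/s_i&\ge-m+\tfrac12\textstyle\sum_iz_i/\bar u_i .
\end{aligned}$$
Adding them gives
$$\mathcal P_z(\bar u)\le\tfrac12\mathcal P_z(v)+2m-\tfrac1{16}\textstyle\sum_iz_i/v_i. \tag{9}$$

Next we pass from $\bar u$ to $u$. By (8), $u\approx_{2/m}\bar u$ and $\Phi(u)\le\Phi(\bar u)+1$. The gradient of the convex function $\Phi-\kappa F$ at $\bar u$ has dual local norm at most $\|\bar u-v\|_{V^{-1}}+\sqrt m=O(\sqrt m)$. Hence $\kappa F(u)\le\kappa F(\bar u)+O(1)$. Since $\bar u>v/2$, the last term of (9) absorbs the change in $\frac12\sum_iz_i/\bar u_i$. Thus $\mathcal P_z(u)\le15m$.

Raising coordinates to $1/\kappa$ does not increase $f$, $\tau$, or $\sum_iz_i/u_i$, and it increases $\kappa\psi$ by at most $m$. So $\mathcal P_z\le16m$ at the new point. After $\kappa$ is replaced by $\frac32\kappa$, it is at most $24m$. The other two conditions follow from $\bar u\le5/2$ and $\tau(\bar u)\le5$. ∎

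## 4 Solving a subproblem in matrix multiplication time

In this section $v$ and $\kappa$ are fixed, and $\widehat O$ hides factors $m^{o(1)}$. No implied constant depends on $\kappa$ or $p$. Our goal is the following.

**Proposition 8.** *With high probability, $\bar u$ can be computed to negligible error in $\widehat O(m^{\omega_*})$ operations.*

Put $\mathsf T(m^a)=m^{\omega(a)}$ for $0\le a\le1$, and extend $\mathsf T$ by constants outside $[1,m]$. Products, Woodbury updates, and QR and Cholesky factorizations in which one dimension is at most $r$ cost $\widehat O(\mathsf T(r))$ [DDH07]. The function $\omega(a)$ is convex [LR83]. Checking the endpoints $a=1/2$ and $a=1$ therefore gives
$$\mathsf T(r)\le m^{\omega_*}\sqrt{r/m}\qquad(r\ge\sqrt m). \tag{10}$$

### 4.1 Properties of $\Phi$

Write $\nabla^2\Phi=M+\nabla^2h$, where
$$M(u)=\kappa\nabla^2f(u)+V^{-1},\qquad h(u)=\kappa\psi(u)-\textstyle\sum_i\log s_i(u)=\sum_ih_i(u_i).$$
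Let $d$ be the Riemannian distance on $\Omega$ defined by the norms $\|\cdot\|_u$. Cauchy–Schwarz along a segment gives $d(u,u')^2\le S_\Phi(u,u')$.

For positive definite $X$ and $X'$, let $\varrho(X,X')$ be the Euclidean norm of the vector of logarithms of the eigenvalues of $X^{-1}X'$. This is the Riemannian distance for the metric $\|X^{-1/2}\dot XX^{-1/2}\|_F$ [Bha07, Chapter 6].

**Lemma 9.** *If $d(u,u')\le r$, then*
$$\|\log(s(u')/s(u))\|_2\le r,\qquad\varrho(H(u),H(u'))\le r/\sqrt\kappa,\qquad\varrho(M(u),M(u'))\le10r .$$

*Proof.* It suffices to compare speeds along a curve. The first bound follows from $\|\dot u/s\|_2\le\|\dot u\|_u$. For the second, put $E=H^{-1/2}\dot HH^{-1/2}$. Then $\kappa\|E\|_F^2\le\|\dot u\|_u^2$ by (1).

For the third, let $b_i=H^{-1/2}a_i$, and let $W$ have rows $b_i\otimes b_i$. Then $\nabla^2f=WW^\top$ and $\dot M=-2\kappa W(E\otimes I)W^\top$. The matrix $Z=\sqrt\kappa M^{-1/2}W$ has norm at most one, and $M^{-1}\preceq V$. Thus
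$$\|M^{-1/2}\dot MM^{-1/2}\|_F^2\le4\|Z(E\otimes I)\|_F^2\le4\kappa\textstyle\sum_iv_i\tau_i(u)\,b_i^\top E^2b_i .$$
On $\Omega$ we have $v\le2u$, and hence $\tau(u)\le12$. Since $\sum_iu_ib_ib_i^\top=I$, the right side is at most $96\kappa\|E\|_F^2\le96\|\dot u\|_u^2$. ∎

**Errors.** Call $u\in\Omega$ *near* if $s(u)\approx_{O(\log m)}s(v)$ and $\|u-v\|_v\le m^{O(1)}$. For fixed constants, the near points form a convex set. By (8), on this set $\Phi$ is smooth and strongly convex in $\|\cdot\|_v$, with constants $m^{\pm O(1)}$. We measure errors in points by $\|\cdot\|_v$ and errors in gradients by its dual norm. At near points, one is negligible exactly when the other is.

The barrier gives
$$D_\Phi(u,u')\ge\textstyle\sum_i(\rho_i-1-\log\rho_i),\qquad\rho=s(u)/s(u'). \tag{11}$$
So if $u'$ is near and $S_\Phi(u,u')\le m^{O(1)}$, then $u$ is near. The minimizer $\bar u$ is near as well. Indeed, Lemma 7 gives $s(\bar u)/s(v)=O(m)$ and $D_\Phi(v,\bar u)=O(m)$, and (11) bounds the reverse ratio.

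### 4.2 Applying relative smoothness to a surrogate

By a Cholesky factorization, compute a matrix $B$ with the column space of $A$ and $B^\top VB=I$. Put $X(u)=B^\top UB$, so that $X(u)\succ I/2$ on $\Omega$. We also compute $Q(v)$, $\nabla^2\Phi(v)$, and $\nabla^2\Phi(v)^{-1}$.

Define $\varphi$ on $\mathbb R$ by $\varphi(1)=\varphi'(1)=0$ and
$$\varphi''(t)=1\quad(t\le3/2),\qquad\varphi''(t)=t^{-2}\quad(t>3/2).$$
Let $\Psi$ be $\Phi$ with $f$ replaced by $\widehat f(u)=\operatorname{tr}\varphi(X(u))$. For $t\ge1/2$ we have $1/4\le t^2\varphi''(t)\le4$. The trace of a convex function of a symmetric matrix is convex, so on $\Omega$,
$$\tfrac14D_\Phi\le D_\Psi\le4D_\Phi. \tag{12}$$

**Lemma 10.** *Let $u\in\mathbb R^m$ satisfy $\|u-v\|_v\le m^{O(1)}$. If $X(u)$ has $r$ eigenvalues outside $[3/4,5/4]$, then $\kappa\nabla\widehat f(u)$ can be computed to negligible error in $\widehat O(\mathsf T(r))$ operations.*

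*Proof.* Write $\varphi'(t)=t-1+\chi(t)$. The function $\chi$ is $1$-Lipschitz and vanishes for $t\le3/2$. Then
$$\nabla\widehat f(u)=\nabla^2f(v)(u-v)+\operatorname{diag}\bigl(B\chi(X(u))B^\top\bigr).$$
Compute $\chi(X(u))$ by Lemma 16. An error $E$ in this matrix changes $\kappa\nabla\widehat f$ by at most $\sqrt\kappa\|E\|_F$ in the dual norm, by (1). Since $\|X(u)-I\|_F\le\|u-v\|_v/\sqrt\kappa$, either $\kappa\le m^{O(1)}$, or $r=0$ and there is no error. ∎

Apply Lemma 15 to $\Phi$, with reference function $\Psi$ and starting point $v$. By (12) and Lemma 7, $O(\log m)$ steps suffice, and each step has $S_\Psi=O(m)$. Each step uses one gradient of $\Phi$, which costs $\widehat O(m^\omega)$, and one solution of the following problem.

> **Tilted problem.** We are given a near point $x_0$ with $d(v,x_0)=\widehat O(\sqrt m)$ and a vector $g$. The point $x_1$ defined by $\nabla\Psi(x_1)=\nabla\Psi(x_0)+g$ is promised to satisfy $S_\Psi(x_0,x_1)=O(m)$. Find $x_1$ to negligible error.

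### 4.3 Small $\kappa$: acceleration

**Lemma 11.** *If $\kappa\le\sqrt m$, the tilted problem can be solved in $\widehat O(m^{\omega_*})$ operations.*

*Proof.* Let $G=\Psi-\langle\nabla\Psi(x_0)+g,\cdot\rangle$, whose minimizer is $x_1$. We have $0\le\varphi''\le1$, and $\nabla^2f(v)\preceq6V^{-1}$ by (2). So $G-h$ is $1$-strongly convex and $(6\kappa+1)$-smooth on all of $\mathbb R^m$ in the norm $\|\cdot\|_{V^{-1}}$. The proximal map of $h$ consists of $m$ scalar problems with polynomially bounded data, which we solve by bisection.

Run accelerated proximal gradient descent from $x_0$. It produces iterates $z_k$ and takes gradients at $(1+\beta)z_k-\beta z_{k-1}$, where $0\le\beta\le1$. With negligible gradient and proximal errors, [SLB11, Proposition 4] gives
$$G(z_k)-G(x_1)\le4\bigl(1-(6\kappa+1)^{-1/2}\bigr)^k\bigl(G(x_0)-G(x_1)\bigr)+\text{a negligible term}.$$
Thus $O(\sqrt\kappa\log m)$ iterations suffice. By (12), $D_f(z_k,x_1)=O(m/\kappa)$ throughout.

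By (4), $H(x_1)^{-1}H(z_k)$ has $O(m/\kappa)$ eigenvalues outside $[e^{-1/30},e^{1/30}]$. By Lemma 9, $H(v)^{-1}H(x_1)$ has $\widehat O(m/\kappa)$ such eigenvalues. The Courant–Fischer theorem then shows that $X(z_k)-I$ has $\widehat O(m/\kappa)$ eigenvalues of magnitude above $1/12$. By Weyl's inequalities, Lemma 10 applies at every query point with $r=\widehat O(m/\kappa)$.

The total cost is $\widehat O(\sqrt\kappa\,\mathsf T(m/\kappa))$, and (10) completes the proof. ∎

### 4.4 Large $\kappa$: long steps with lazy updates

Assume $\kappa>\sqrt m$, and let $\eta=1/(100\log_2m)$. For $j\le\log_2m$, a *level-$j$ anchor at $x$* consists of a point $\tilde x\in\Omega$ and explicit matrices $R$, $\widetilde M$, $N$ such that
$$s(\tilde x)\approx_{j\eta}s(x),\qquad\widetilde M=(RR^\top)^{-1}\approx_{5j\eta}M(x),\qquad N=\bigl(\widetilde M+\nabla^2h(\tilde x)\bigr)^{-1}.$$
A level-$0$ anchor costs $\widehat O(m^\omega)$ operations. In the next two lemmas, $x$ and $x'$ are near points at distance $\widehat O(\sqrt m)$ from $v$.

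**Lemma 12.** *Given $x'$ and a level-$j$ anchor at $x$, a level-$(j+1)$ anchor at $x'$ can be computed in $\widehat O(\mathsf T(d(x,x')^2+\sqrt m))$ operations.*

*Proof.* We first approximate $M(x')$ explicitly. By Lemma 9, $X=X(x')$ has $\widehat O(\sqrt m)$ eigenvalues outside $[1-\eta/20,1+\eta/20]$. Apply Lemma 16 with $\chi(t)=\operatorname{clip}(t)/t-1$, where clipping is to $[1-\eta/10,1+\eta/10]$. Since $Q(x')=BX^{-1}B^\top$, this gives
$$Q'=Q(v)+B\chi(X)B^\top\approx_{\eta/2}Q(x').$$
The relation survives the negligible error in $\chi(X)$, because $\|X\|\le m^{O(1)}$. Hence $M'=\kappa\,Q'\circ Q'+V^{-1}\approx_\eta M(x')$.

Let $r=d(x,x')$, $\beta=(5j+2)\eta$, and $Y=R^\top M'R$. The eigenvalues of $Y$ lie in $[m^{-O(1)},m^{O(1)}]$. By Lemma 9, all but $O(r^2/\eta^2)$ of them lie in $[e^{-\beta},e^\beta]$. Apply Lemma 16 again, now with $\chi(t)=\sqrt{\operatorname{clip}(t)/t}-1$ and clipping to $[e^{-\beta-\eta},e^{\beta+\eta}]$. Set $R'=R(I+\chi(Y))$. Allowing for the negligible error, $R'^\top M'R'\approx_{\beta+2\eta}I$. Therefore $(R'R'^\top)^{-1}\approx_{5(j+1)\eta}M(x')$.

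Finally, replace $\tilde x_i$ by $x'_i$ whenever $|\log(s_i(x')/s_i(x))|>\eta$. By Lemma 9, this changes at most $r^2/\eta^2$ coordinates. Both $RR^\top$ and $\nabla^2h(\tilde x)$ have now changed by factored matrices of rank $O(r^2/\eta^2)$. Two Woodbury updates give the new $\widetilde M$ and $N$. ∎

**Lemma 13.** *Given an anchor at $x$ and the vector $y=\nabla\Psi(x')$, in $\widehat O(\mathsf T(\sqrt m))$ operations one can either find $x'$ to negligible error or report failure. With high probability the output is correct, and there is no failure if $S_\Psi(x,x')\le2\sqrt m$.*

*Proof.* Assume first that $S_\Psi(x,x')\le2\sqrt m$. Put $G=\Psi-\langle y,\cdot\rangle$.

*A reference function.* Call the interval $\{t:t-v_i/2\approx_1s_i(x)\}$ the *zone* of coordinate $i$. Define $\tilde h_i$ by $\tilde h_i(x_i)=\tilde h_i'(x_i)=0$, with $\tilde h_i''=h_i''(\tilde x_i)$ in the zone and $\tilde h_i''=h_i''$ outside it. Then $\tilde h_i''\approx_3h_i''$ everywhere. Let
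$$\Theta(u)=\tfrac12\|u-x\|_{\widetilde M}^2+\textstyle\sum_i\tilde h_i(u_i).$$

On the convex set $\mathcal L=\{G\le G(x)+1\}$, (12) gives $D_\Phi(u,x')=O(\sqrt m)$. Since $\kappa>\sqrt m$, it follows that $D_f(u,x')=O(1)$. By (3) and (4), $M(u)\approx_{O(1)}M(x)$ on $\mathcal L$. So $D_G$ and $D_\Theta$ agree there up to a constant factor.

Lemma 15 now minimizes $G$ in $O(\log m)$ steps $u_j\mapsto u_{j+1}$ inside $\mathcal L$, each with $S_\Theta=O(\sqrt m)$. The iterates stay at distance $\widehat O(\sqrt m)$ from $v$. By Lemmas 9 and 10, each gradient of $G$ costs $\widehat O(\mathsf T(\sqrt m))$.

*Carrying out one step.* We must minimize $\Theta-\langle y',\cdot\rangle$ for a known $y'$, starting from $u_j$ with gap $O(\sqrt m)$. We use the damped Newton method. The Hessian of $\Theta$ varies by at most a constant factor on local balls of small constant radius. Let $\lambda$ be the Newton decrement. A step of size $c/\max(1,\lambda)$, for a small constant $c$, therefore decreases the objective by a constant multiple of $\min(\lambda,\lambda^2)$. Once $\lambda$ is below a small constant, the gap is $O(\lambda^2)$. Hence $O(\sqrt m)$ Newton steps give negligible error.

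For a Newton iterate $u$, each of $D_\Theta(u,u_{j+1})$, $D_\Phi(u_{j+1},x')$, and $D_\Phi(x,x')$ is $O(\sqrt m)$. Inequality (11) also holds for $D_\Theta$, up to a constant factor. So in each of these three pairs, only $O(\sqrt m)$ slacks differ by a factor above $e^{1/3}$. Consequently the set $J$ of coordinates of $u$ outside their zones has size $O(\sqrt m)$.

At $u$, the gradient and the Hessian have the forms
$$b=N^{-1}(u-x)+e-y'\qquad\text{and}\qquad N^{-1}+\Delta,$$
where the vector $e$ and the diagonal matrix $\Delta$ are supported on $J$. With $Ny'$ precomputed, the Newton direction
$$w=(I+N\Delta)^{-1}(u-x+Ne-Ny')$$
costs $O(m|J|+|J|^3)=O(m^{3/2})$ operations. The identity $N^{-1}w=b-\Delta w$ lets us maintain $N^{-1}(u-x)$, and hence $b$ and $\lambda^2=\langle b,w\rangle$. All the Newton steps together cost $O(m^2)$.

*Without the assumption.* Run the same procedure, and stop it if it exceeds the time bound just proved. Accept its output $u$ only if $u$ is near and $\nabla\Psi(u)-y$, computed within the same time bound, is negligible. The norms in these tests cost $O(m^2)$ operations. An accepted point is correct by strong convexity on the set of near points. ∎

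**Lemma 14.** *If $\kappa>\sqrt m$, the tilted problem can be solved in $\widehat O(m^{\omega_*})$ operations.*

*Proof.* For $0\le t\le1$, define $x_t$ by $\nabla\Psi(x_t)=\nabla\Psi(x_0)+tg$. For an interval $I=[t,t']$, put
$$S_I=S_\Psi(x_t,x_{t'})=|I|\,\langle g,x_{t'}-x_t\rangle\ge0 .$$
The function $t\mapsto\langle g,x_t\rangle$ is nondecreasing, so $S_I$ is monotone under inclusion. In particular, every $x_t$ is near and at distance $\widehat O(\sqrt m)$ from $v$. Over the $2^j$ dyadic intervals of depth $j$, telescoping and Cauchy–Schwarz give
$$\textstyle\sum_IS_I=O(2^{-j}m),\qquad\sum_I\sqrt{S_I}=O(\sqrt m). \tag{13}$$

We process $[0,1]$ recursively, starting from a level-$0$ anchor at $x_0$. Given an anchor at the left endpoint of $I$, first try to reach the right endpoint by Lemma 13. If this fails:

1. Process the left half of $I$ with the same anchor.
2. Move that anchor to the midpoint by Lemma 12.
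3. Process the right half of $I$ with the new anchor.

Each target is specified by its gradient, so errors do not accumulate along the path.

An interval is split only if $S_I>\sqrt m$. By (13), the depth is at most $\frac12\log_2m+O(1)$, and this also bounds the anchor levels. For a split interval, the anchor update and the attempts on its two halves cost $\widehat O(\mathsf T(S_I))$. By (10), this is $\widehat O(m^{\omega_*}\sqrt{S_I/m})$. By (13), each depth costs $\widehat O(m^{\omega_*})$ in total. ∎

Lemmas 11 and 14, together with the reduction in Section 4.2, prove Proposition 8.

*Proof of Theorem 2 and Corollary 3.* Start from $v=\mathbf 1$ and $\kappa=2$, and alternate Proposition 8 with Lemma 7.

In each round, check that the computed point lies in $\Omega$ and has Newton decrement at most $m^{-2}$ for $\Phi$. This check is deterministic and costs $\widehat O(m^\omega)$. By (8), it implies the hypothesis of Lemma 7. Repeat the round if the check fails or the time bound is exceeded. The expected number of repetitions is $O(1)$.

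After $O(\log(m/\delta))$ rounds we have $F(v)-F_*\le\delta^2/3$. Apply Lemma 4 with $\delta=\epsilon/p$ for Theorem 2, and with $\delta=\epsilon$ for Corollary 3. ∎

## 5 Conclusion

After a nearly dimension-free setup, further digits of the Lewis weights cost a number of leverage score computations that does not depend on $p$, and their amortized cost tends to zero. For nearly square matrices, the whole computation fits in current matrix multiplication time, up to a factor $m^{o(1)}\log(p/\epsilon)$.

Several questions remain open. We prove no lower bounds, so we do not know whether the terms $p^{2/5}L^{4/5}$ and $L/\log L$ are optimal. For tall matrices, Theorem 2 does not match the cost of one leverage score computation. Since $\omega_*\ge9/4$, it would also not benefit from a bound $\omega<9/4$. Finally, we have not analyzed bit complexity.

## A Technical lemmas

The first lemma is a sublevel-set form of relatively smooth descent [LFN18, GSZ26].

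**Lemma 15.** *Let $G$ and $\Theta$ be differentiable, strongly convex functions on $\Omega$ that tend to infinity at its boundary. Let $u_*$ minimize $G$. Suppose $c^{-1}D_\Theta\le D_G\le cD_\Theta$ on $\mathcal L=\{G\le\beta\}$. For $u$ with $G(u)<\beta$, define $u^+$ by $\nabla\Theta(u^+)=\nabla\Theta(u)-\frac1{2c}\nabla G(u)$. Then*
$$G(u^+)\le G(u)-cS_\Theta(u,u^+),\qquad D_\Theta(u_*,u^+)\le\bigl(1-\tfrac1{2c^2}\bigr)D_\Theta(u_*,u).$$

*Proof.* The convex function $G(u)+\langle\nabla G(u),\cdot-u\rangle+2cD_\Theta(\cdot,u)$ is minimized at $u^+$. It is therefore at most $G(u)$ on the segment $[u,u^+]$. It also dominates $G$ on $\mathcal L$. So the segment never reaches the level $G=\beta$, and $u^+\in\mathcal L$.

The first inequality now follows from $\langle\nabla G(u),u^+-u\rangle=-2cS_\Theta(u,u^+)$ and $D_G(u^+,u)\le cS_\Theta(u,u^+)$. For the second, the three-point identity gives
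$$\begin{aligned}2c\bigl[D_\Theta(u_*,u^+)-D_\Theta(u_*,u)+D_\Theta(u^+,u)\bigr]&=G(u_*)-G(u^+)-D_G(u_*,u)+D_G(u^+,u)\\&\le-c^{-1}D_\Theta(u_*,u)+cD_\Theta(u^+,u).\qquad∎\end{aligned}$$

In both of our applications, $c=O(1)$, the starting point and $u_*$ are near, and $D_G$ is within a constant factor of $D_\Phi$. The two inequalities then keep $S_\Phi(u^+,u_*)$ polynomially bounded, so every $u^+$ is near. On near points, $G$ and $\Theta$ are smooth and strongly convex with constants $m^{\pm O(1)}$. A negligible error in a gradient or a step thus adds only a negligible term to each inequality. Hence $O(\log m)$ inexact steps give $u_*$ to negligible error.

**Lemma 16.** *Let $Y$ be a symmetric matrix with $\|Y\|\le m^{O(1)}$, given as a product of $O(1)$ matrices with dimensions at most $m$. Let $a\le b$ be $O(1)$ in magnitude, and let $\eta\ge1/\mathrm{polylog}(m)$. Suppose that $\chi$ vanishes on $[a-\eta,b+\eta]$ and is $m^{O(1)}$-Lipschitz on a known interval containing this one and the spectrum of $Y$. Let $r$ be the unknown number of eigenvalues of $Y$ outside $[a,b]$.*

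*With high probability, $\widehat O(\mathsf T(r))$ operations produce a factored symmetric matrix of rank $O(r)$ that differs negligibly from $\chi(Y)$. If $r=0$, the output is exactly zero.*

*Proof.* Extend $\chi$ by constants outside the known interval, and shift so that $a=-b$. Let $Z=(Y/(b+\eta))^q$, with $q=\mathrm{polylog}(m)$ large enough that the $(r+1)$-st singular value of $Z$ is negligible.

For $k=0,1,2,4,\dots$, draw a Gaussian matrix $\Gamma$ with $k$ columns. By a QR factorization, compute a projector $\Pi=OO^\top$ of rank at most $k$ whose range contains that of $Z\Gamma$. Stop when $\|(I-\Pi)Zg\|$ is below a negligible threshold, where $g$ is a fresh Gaussian vector. With high probability this norm is within a factor $m^{O(1)}$ of $\|(I-\Pi)Z\|$. For $k\ge r$, the latter is with high probability at most $m^{O(1)}$ times the $(r+1)$-st singular value of $Z$ [HMT11, Theorem 9.1]. So we stop with $k\le2r$ and with $\|(I-\Pi)Z\|$ negligible.

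Let $P$ be the spectral projector of $Y$ for the eigenvalues of magnitude above $b+\eta$. Then $\|(I-\Pi)P\|\le\|(I-\Pi)Z\|$. The projector $\Pi_1$ onto the range of $\Pi P$ is therefore negligibly close to $P$. Moreover, the range of $\Pi-\Pi_1$ is orthogonal to that of $P$. Hence $\Pi'=P+\Pi-\Pi_1$ is a projector that is negligibly close to $\Pi$.

The matrix $\Pi'Y\Pi'$ is the orthogonal sum of $PYP$ and a matrix of norm at most $b+\eta$. Thus $\chi(\Pi'Y\Pi')=\chi(Y)$. A Lipschitz function acts on symmetric matrices with the same Lipschitz constant in the Frobenius norm. It follows that
$$\chi(\Pi Y\Pi)=O\,\chi(O^\top YO)\,O^\top$$
is negligibly close to $\chi(Y)$. Finally, a symmetric matrix of order $k$ can be diagonalized with negligible backward error in $\widehat O(k^\omega)$ operations [BGKS19, Sha24]. ∎
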